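\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\haus}{\mathcal{H}}
\newcommand{\spt}{\mathrm{spt}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\del}{\partial}

\begin{document}

\title[Sharp Boundary Regularity]{A sharp boundary regularity theorem for area-minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how smooth the boundary has to be in the Hardt--Simon theorem. In every dimension, an area-minimizing hypersurface is regular along its boundary if the tangent planes of the boundary have modulus of continuity $c/|\log r|$ with $c$ small. This is weaker than a Dini condition. For large $c$ the conclusion is false: we construct a $C^1$ Jordan curve in $\R^3$ with this modulus, all of whose area-minimizing surfaces have infinite genus.
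\end{abstract}

\maketitle

\section{Introduction}

The boundary regularity theorem of Hardt and Simon \cite{HS} says that a mass-minimizing integral $n$-current in $\R^{n+1}$, bounded by a $C^{1,\alpha}$ submanifold $\Gamma$, is regular near every point of $\Gamma$. In particular, every $C^{1,\alpha}$ Jordan curve in $\R^3$ bounds an embedded least-area surface of finite genus. The theorem holds for all $n$ because a linear boundary is very rigid: a minimizing cone bounded by an $(n-1)$-plane is flat. Edelen and Wang \cite{EW} found a short proof of this fact for multiplicity-one cones in a half-space, and derived from it a Bernstein theorem in all dimensions.

Blow-ups have linear boundary as soon as $\Gamma$ is $C^1$, so one may ask whether this rigidity alone gives regularity. We show that it does not, and we find the threshold.

Let $n\ge2$, let $T$ be a mass-minimizing integral $n$-current in an open subset of $\R^{n+1}$, and suppose $\del T=[\Gamma]$ for an oriented, properly embedded $C^1$ submanifold $\Gamma$. We call $p\in\Gamma$ \emph{regular} if near $p$ one of the following holds:
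\begin{enumerate}
\item $T=[M]$, where $M$ is a bi-Lipschitz image of a half-ball, with boundary $\Gamma$, and $M\setminus\Gamma$ is smooth;
\item $T=Q[N^+]+(Q-1)[N^-]$, where $Q\ge2$ and $N^\pm$ are the two pieces into which $\Gamma$ cuts a smooth minimal hypersurface $N$.
\end{enumerate}
We measure the flatness of $\Gamma$ at $p$ by
\[
\beta_p(r)=\sup\left\{\frac{d(x,p+T_p\Gamma)}{|x-p|} : x\in\Gamma,\ 0<|x-p|\le r\right\}.
\]

\begin{theorem}\label{thm:main1}
There is a constant $c(n)>0$ with the following property. If $T$ and $\Gamma$ are as above, $p\in\Gamma$, and
\[
\liminf_{r\to0}\ \frac{1}{\log\log(1/r)}\int_r^1\beta_p(s)\,\frac{ds}{s}<c(n),
\]
then $p$ is regular.
\end{theorem}

The hypothesis holds everywhere if the tangent planes of $\Gamma$ have modulus of continuity $c/|\log r|$ with $c$ small. In particular it holds if they are Dini continuous. The modulus $1/|\log r|$ is optimal.

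\begin{theorem}\label{thm:main2}
There is a $C^1$ Jordan curve $\Gamma\subset\R^3$, smooth except at $0$, whose unit tangent has modulus of continuity $C/|\log r|$, such that the following holds. If $T$ is any integral current of least mass with $\del T=[\Gamma]$, then $\spt T\setminus\Gamma$ has infinite genus in every neighborhood of $0$.
\end{theorem}

Taking a product with $\R^{n-2}$ shows that Theorem \ref{thm:main1} is sharp in every dimension, up to the value of $c(n)$. We do not determine the best constant.

Fleming \cite{Fl} gave an example of infinite topology with a rectifiable boundary curve, and De Lellis, De Philippis and Hirsch \cite{DDH} gave one with smooth boundary in codimension two, for a non-Euclidean metric. We know of no earlier example in codimension one with $C^1$ boundary. In the positive direction, Allard \cite{All} treated points of density $1/2$ in any codimension, and Bourni \cite{Bo} lowered his hypothesis to $C^{1,\alpha}$. The theorem of \cite{HS} was extended to boundaries with multiplicity in \cite{Wh83}, and to Riemannian manifolds in \cite{St}; see \cite{DDHM} for higher codimension. For anisotropic energies the Bernstein theorem of \cite{EW} was proved in \cite{DMYZ}. Recently Novack and Resende \cite{NR} showed that anisotropic almost-minimizers have a flat blow-up at each point of a differentiable boundary. Theorem \ref{thm:main2} shows that at this level of smoothness a flat blow-up does not imply regularity, even for area.

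\vspace{3mm}

All of the difficulty is at points where $T$ has sheets on both sides of $\Gamma$.

\begin{example}
The model is a plane with multiplicity $2$ on one side of a line and $1$ on the other. It is the blow-down of half of Enneper's surface \cite{Wh96}, in which the gap between the two sheets grows like $r^{2/3}$. Heuristically, once the sheets separate, their gap becomes larger relative to $r$ as $r$ decreases. So at a point with this tangent cone they ought to coincide.

Two effects work against this. If $\Gamma$ bends towards the double side, the Hopf lemma fails, and the relative gap can decay like $\exp(-c\int_r^1\beta\,ds/s)$. If $\Gamma$ also oscillates rapidly, it binds the sheets together, provided their relative slopes are below a power of $\beta$. These two quantities balance when $\beta\sim1/|\log r|$.
\end{example}

We first show in Lemma \ref{lem:cone} that all tangent cones are flat. Theorem \ref{thm:main1} then comes from two opposing estimates. Lemma \ref{lem:decay} bounds the height of $T$ by a power of $\beta$. It uses a harmonic blow-up modelled on \cite{HS}, but it cannot use the monotonicity formula as they do, since the error terms need not be summable. Lemma \ref{lem:hopf} bounds the gap between the sheets from below. The bound is familiar for harmonic functions (see \cite{KM}). We obtain it with no information on $T$ near $\Gamma$, by applying Frankel's argument \cite{Fr} in a conformal metric on the universal cover of the complement of $\Gamma$.

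For Theorem \ref{thm:main2} we wind a thin helix around a slightly bent curve. Bending flattens the two sheets on one side but steepens the single sheet on the other. We correct this at a sequence of scales, reading off the required correction from the least area.

\section{Preliminaries}

Our notation for currents follows \cite{Sim}. We write $\|T\|$ for the mass measure, $[M]$ for integration over $M$, and $\nabla$ for the tangential gradient. The density ratio is $\theta_T(p,r)=\omega_n^{-1}r^{-n}\|T\|(B_r(p))$. If $f$ is an integer-valued $BV$ function, $\del f$ is the boundary of the corresponding $(n+1)$-current.

Write $x=(y,z)\in\R^{n-1}\times\R^2$ and $L=\{z=0\}$. We call $\Gamma$ an \emph{$\eps$-graph} if it is given by $z=\varphi(y)$, with $\varphi\in C^1$, $\varphi(0)=0$ and $|D\varphi|\le\eps$. A \emph{flat cone} is a current $Q[H^+]+(Q-1)[H^-]$ with boundary $[L]$, where $Q\ge1$ and $H^\pm$ are the halves of an oriented hyperplane containing $L$. It has density $Q-1/2$. We call $H^+$ its \emph{heavy} side and $H^-$ its \emph{light} side.

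We use the following facts about a minimizing $T$ with $\del T=[\Gamma]$. Those without a reference are standard; see \cite{Fed,Sim}.

(A) Away from $\Gamma$, $T$ is locally a finite sum of nested minimizing boundaries. It is smooth outside a set of dimension at most $n-7$, and at any point having a tangent cone in a half-space. When $n=2$ its curvature is at most $C/r$ at the center of any ball $B_r$ in its domain which misses $\Gamma$. Minimizers without boundary which converge to $Q$ times a hyperplane are locally sums of $Q$ ordered, equally oriented minimal graphs. We call these \emph{sheets}.

(B) If $\|T\|=\|T'\|+\|T-T'\|$ then $T'$ is minimizing. If $M$ is a component of the interior regular set, then $[M]$ has no boundary outside $\Gamma$, and for connected $\Gamma$ its boundary is an integer multiple of $[\Gamma]$. Two stationary integral hypersurfaces whose supports meet in an $\haus^{n-2}$-null set have disjoint supports \cite{Il}.

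(C) We have $|\int\mathrm{div}_TX\,d\|T\||\le\int_\Gamma|X|\,d\haus^{n-1}$ for compactly supported vector fields $X$.

(D) Minimizers of bounded mass, bounded by $\eps_i$-graphs with $\eps_i\to0$, subconverge as currents and varifolds to a minimizer with boundary $[L]$. For such a minimizer $\theta_T(0,r)$ is nondecreasing, and $T$ is conical on any annulus where it is constant.

(E) If $\Gamma$ is smooth then all its points are regular, and every minimizing cone with boundary $[L]$ is flat \cite{HS}.

(F) There is $\eta(n)>0$ such that if $0\in\Gamma$, $\Gamma$ is $\eta$-close to $L$ in $C^3$, and $\theta_T(0,1)\le1/2+\eta$, then in $B_\eta$ the current $T$ is a $C^2$ hypersurface with boundary, with curvature at most $C(n)$ (\cite{All} and Schauder estimates).

The next lemma replaces monotonicity when $\Gamma$ is only $C^1$.

\begin{lemma}\label{lem:density}
Suppose $\Theta>0$ is not of the form $Q-1/2$. There is $\eps(n,\Theta)>0$ such that if $T$ is minimizing in $B_1$, $\Gamma$ is an $\eps$-graph, and $\theta_T(0,1)\le\Theta$, then $\theta_T(0,r)\le\Theta$ for all $r\le1/2$.
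\end{lemma}

\begin{proof}
By iteration it suffices to treat $r\in[1/4,1/2]$. If this case fails, (D) gives a minimizer $T$ with boundary $[L]$ and $\theta_T(0,r)=\Theta$ for $1/2<r<1$. On this annulus $T$ agrees with a cone of density $\Theta$. The cone has the same mass as $T$ in $B_{3/4}$, so it is minimizing too. This contradicts (E).
\end{proof}

The existence of one flat tangent cone is a special case of \cite{NR}. For area there is a short direct proof, which we include.

\begin{lemma}\label{lem:cone}
At each $p\in\Gamma$ there is an integer $Q\ge1$ with $\lim_{r\to0}\theta_T(p,r)=Q-1/2$, and every tangent cone at $p$ is flat. If $Q=1$ then $p$ is regular.
\end{lemma}

\begin{proof}
We may assume $p=0$, $T_0\Gamma=L$, and that $\Gamma$ is an $\eps$-graph in $B_1$ with $\eps$ small. Let $H$ be the current with boundary $[\Gamma]$ swept out by the rays from $\Gamma$ in the direction $e_n$, and write $T=H+\del f$. For a function $u$, let $u^k$ denote its truncation at the levels $\pm k$.

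By the coarea formula $\|\del(f-f^k)\|(B_{3/4})\to0$ as $k\to\infty$. Fix $k$ large, and let $M$ have least mass among currents with boundary $[\Gamma]$ which agree with $H+\del(f-f^k)$ outside $\overline{B_{1/2}}$. Any such minimizer has $\theta_M(0,1/2)\le1$.

Write $T=M+\del u$, with $u=f^k$ outside $\overline{B_{1/2}}$. Then $M'=T-\del u^k$ and $T'=M+\del u^k$ are competitors for $M$ and $T$. At $\haus^n$-a.e.\ point their signed multiplicities lie between those of $M$ and $T$, and have the same sum. So $\|M'\|+\|T'\|\le\|M\|+\|T\|$, and $M'$ is also a minimizer. Comparing $T$ with $M'+\del(u^k1_{\R^{n+1}\setminus B_r})$, and applying Lemma \ref{lem:density} to $M'$, we get for a.e.\ small $r$
\[
\|T\|(B_r)\le\|M'\|(B_r)+k\haus^n(\del B_r)\le Cr^n .
\]
Lemma \ref{lem:density} now shows that the upper and lower limits of $\theta_T(0,r)$ agree. By (D) and (E) all blow-ups are flat cones.

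Suppose $Q=1$. Applying Lemma \ref{lem:density} at nearby points gives $\limsup\theta_T(p_i,r_i)\le1/2$ whenever $\Gamma\ni p_i\to0$ and $r_i\to0$. By (D) and (E) the corresponding rescalings subconverge to a half-hyperplane, smoothly away from $L$. So for small $|y|$ and $\rho>0$, the circle $\vartheta\mapsto(y,\varphi(y)+\rho e^{i\vartheta})$ meets $\spt T$ exactly once, almost orthogonally, at a smooth point of multiplicity one. The angle $\vartheta(y,\rho)$ of this point satisfies $\rho|D\vartheta|\le1$, and gives the required bi-Lipschitz parametrization.
\end{proof}

\section{Proof of Main Theorems}

Theorem \ref{thm:main1} will follow from Lemmas \ref{lem:linear}--\ref{lem:hopf}, and Theorem \ref{thm:main2} from Lemmas \ref{lem:pin}--\ref{lem:stage}.

We begin by linearizing at a flat cone with $Q\ge2$ and $H^\pm=\{x_{n+1}=0,\ \pm x_n>0\}$. Let $T_i$ be minimizing in balls exhausting $\R^{n+1}$, bounded by $\eps_i$-graphs $\Gamma_i$ with $\eps_i\to0$, and converging to this cone. Suppose that $E_i\to0$, and that on each compact set
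\begin{equation}\label{eqn:blowup}
\sup_{\spt T_i}|x_{n+1}|=O(E_i),\qquad \sup_{\Gamma_i}|z|=O(E_i^3).
\end{equation}
Divide the heights of the sheets by $E_i$. A subsequence converges to harmonic functions $u_1\le\dots\le u_Q$ on $H^+$ and $v_1\le\dots\le v_{Q-1}$ on $H^-$, which are bounded on bounded sets.

\begin{lemma}\label{lem:linear}
If $u_Q-u_1=\alpha x_n$ for a constant $\alpha$, then $\alpha=0$, and all the $u_j$ and $v_j$ are restrictions of one harmonic function on $\R^n$, which is odd in $x_n$.
\end{lemma}

\begin{proof}
Write $x=(x',x_{n+1})$. For a cutoff $\zeta(x')$, taking $X=\zeta^2x_{n+1}e_{n+1}$ in (C) gives
\begin{equation}\label{eqn:cacc}
\int\zeta^2|\nabla x_{n+1}|^2\,d\|T_i\|\le4\int x_{n+1}^2|D\zeta|^2\,d\|T_i\|+O(E_i^3).
\end{equation}
So the $u_j$ and $v_j$ are locally $H^1$ up to $L$.

Let $\chi\in C_c^\infty(\R\setminus\{0\})$. For large $i$ the form $\zeta\,\chi(x_{n+1}/E_i)\,dy_1\wedge\dots\wedge dy_{n-1}$ vanishes on $\Gamma_i$, so $T_i$ annihilates its differential. By \eqref{eqn:cacc}, the strip $|x_n|<s$ contributes at most $C\sqrt s+o(1)$ to this identity. Letting $i\to\infty$ and then $s\to0$, we find that the traces satisfy
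\[
\sum_{j=1}^Q\chi(u_j)=\sum_{j=1}^{Q-1}\chi(v_j)\quad\text{a.e. on }L.
\]
By hypothesis the $u_j$ have a common trace. Letting $\chi$ range over a countable family, we see that this trace is zero, and then that the traces of the $v_j$ are zero. By odd reflection all these functions are smooth up to $L$, and locally $O(|x_n|)$.

Fix $j$ and $k$, and let $w$ equal $u_j$ on $H^+$ and $v_k$ on $H^-$. It suffices to show that $w$ is harmonic in the unit ball $B_1^n$. Let $w_i$ be given by the corresponding sheets of $T_i$. Choose $0\le\lambda\le1$ with $|D\lambda|\le C/s$, equal to $0$ on $B_1^n\cap\{|x_n|\le s\}$ and to $1$ outside $B_2^n\cap\{|x_n|<2s\}$.

The map $F(x)=(x',\lambda(x')x_{n+1})$ has tangential Jacobian at most $1+|\nabla x_{n+1}|^2+x_{n+1}^2|D\lambda|^2$. The integral of $x_{n+1}^2$ over the part of $T_i$ above $B^n_3\cap\{|x_n|<3s\}$ is at most $(Cs^3+o(1))E_i^2$. Hence, by \eqref{eqn:cacc}, $F$ increases the mass by at most $(Cs+o(1))E_i^2$.

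Above $B_1^n\cap\{|x_n|<s\}$, the current $F_\sharp T_i$ is the projection of $T_i$, which has multiplicity at least $Q-1\ge1$. So above $B_1^n$ it contains the graph of $\lambda w_i$ as a summand, with no cancellation. Given $\phi\in C_c^\infty(B_1^n)$, replace this graph by the graph of $\lambda w_i+E_i\phi$. Then restore the boundary by adding a strip of mass $O(E_i^3)$ between $F(\Gamma_i)$ and $\Gamma_i$. Minimality gives, in the limit,
\[
\int_{B^n_1}|D(\lambda w)|^2\le\int_{B^n_1}|D(\lambda w+\phi)|^2+Cs.
\]
As $s\to0$ we have $\lambda w\to w$ in $H^1$, so $w$ is harmonic.
\end{proof}

For the next two lemmas, suppose that $0\in\Gamma$ has density $Q-1/2$ with $Q\ge2$, and that $T_0\Gamma=L$. Write $\beta=\beta_0$, and
\[
I(r)=\int_r^1\beta(s)\frac{ds}s,\qquad e(r)=\min_{P\supset L}\ \sup_{\spt T\cap B_r}\frac{d(\cdot,P)}r,\qquad \bar e(r)=\sup_{s\le r}e(s),
\]
where $P$ ranges over hyperplanes. By Lemma \ref{lem:cone}, $\bar e(r)\to0$ as $r\to0$.

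\begin{lemma}\label{lem:decay}
There is a constant $C$, depending on $T$, such that $\bar e(r)^3\log(1/r)\le C(1+I(r))$ for all small $r$.
\end{lemma}

\begin{proof}
We claim there is $\tau\in(0,1)$ such that for all small $r$
\begin{equation}\label{eqn:decay}
\bar e(\tau r)\le\max\{\bar e(r)/2,\ \beta(r)^{1/3}\}.
\end{equation}
Cubing and summing gives $\sum_{j\le k}\bar e(\tau^jr_0)^3\le C(1+I(\tau^kr_0))$. Since $\bar e$ is monotone, this implies the lemma.

If the claim fails, there are $s_i$ with $is_i\to0$ such that $E_i=e(s_i)>0$ satisfies
\[
e(ts_i)\le2E_i,\qquad\beta(ts_i)\le E_i^3\qquad\text{for all }t\le i.
\]
Rescale by $s_i$, and rotate about $L$ so that an optimal hyperplane at this scale is horizontal, with heavy side $x_n>0$. Optimal hyperplanes at scales $t$ and $2t$ differ by an angle at most $CE_i$. So $|x_{n+1}|\le CE_it(1+|\log t|)$ in $B_t$, and \eqref{eqn:blowup} holds.

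In the limit, $G=u_Q-u_1$ is harmonic on $H^+$ and satisfies $0\le G\le C|x|$. By the Poisson representation,
\[
\frac{G(te_n)}t=\alpha_0+\int_L(t^2+|y|^2)^{-n/2}\,d\mu(y)
\]
for some $\alpha_0\ge0$ and some measure $\mu\ge0$. This quotient increases to a finite limit $\alpha$ as $t\downarrow0$.

We can repeat the blow-up at the scales $t_0s_i$ for fixed $t_0<1$, with the same $E_i$, again making an optimal hyperplane horizontal. The rotation subtracts the same linear function from all the sheets, so $G$ is replaced by $G(t_0x)/t_0$. By a diagonal argument, there is a blow-up at scales $t_is_i$ with $t_i\to0$, still satisfying \eqref{eqn:blowup}, whose gap $\tilde G$ has $\tilde G(te_n)=\alpha t$ for all $t$. Its measure $\mu$ must vanish, so $\tilde G=\alpha x_n$. Lemma \ref{lem:linear} gives $\alpha=0$, and therefore $G=0$.

Now apply Lemma \ref{lem:linear} to the original blow-up. All sheets converge to one odd harmonic function, which by the growth bound is $ax_n$ for some $a$. Thus $l_i=x_{n+1}-aE_ix_n$ is $o(E_i)$ in $L^2(\|T_i\|\llcorner B_2)$, and $O(E_i^3)$ on $\Gamma_i\cap B_2$. The mean value inequality for the subharmonic function $(|l_i|-E_i^2)_+$ gives $e(s_i)=o(E_i)$, a contradiction.
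\end{proof}

For each small $r$ there are $Q$ sheets near the point of the heavy side which has $y=0$ and $|z|=r/2$. As $r$ varies, the top sheets fit together into a connected hypersurface, and so do the bottom sheets. By the strong maximum principle, the two either coincide for all small $r$ or are disjoint for all small $r$.

\begin{lemma}\label{lem:hopf}
If the top and bottom sheets are disjoint, then $e(r)\ge c\exp(-K_0I(r))$ for small $r$. Here $c>0$ depends on $T$, but $K_0$ depends only on $n$.
\end{lemma}

\begin{proof}
We first construct a barrier. Extend $\beta$ by a constant for $s>1$, and put
\[
b(r)=r+4\int_0^\infty\frac{r\beta(s)}{(r+s)^2}\,ds .
\]
Then $b$ is smooth and increasing, and tends to $0$ with $r$. Moreover $b>2\beta$, $rb'+r^2|b''|\le Cb$, and $\int_r^1b\,ds/s\le4I(r)+9$. With $r=|x|$ and $\rho=|z|$, define
\[
G=\exp\Big(-K\int_r^1b\,\frac{ds}s\Big),\qquad F=\frac{bG}r,\qquad\psi=G\rho+AF\rho^2-Fr^2,
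\]
where $A$ and $K$ are to be chosen. We work in a ball so small that $Kb\le1/2$, $\psi\le1$, and $\psi<0$ on $\Gamma\setminus\{0\}$.

At a point off $L$, let $P$ be any hyperplane, with unit normal $\nu$. Put $q=1-(\nu\cdot e_\vartheta)^2$, where $e_\vartheta$ is the unit angular direction around $L$. Then $\tr_PD^2\rho=q/\rho$ and $\nabla^P\rho\cdot\nabla^Pr\ge\rho/r-q$. Also $G''\ge-G'/r$, so $\tr_PD^2G\ge(n-2)G'/r\ge0$. Therefore
\[
\tr_PD^2(G\rho)\ge Gq/\rho+2G'(\rho/r-q)\ge2KF\rho/r .
\]
Since $\tr_PD^2\rho^2\ge2$, we also have, with $C=C(n)$,
\[
\tr_PD^2(F\rho^2)\ge2F-CF\rho/r,\qquad\tr_PD^2(Fr^2)\le CF.
\]
Taking $A=C$ and $K=C^2$, we obtain
\begin{equation}\label{eqn:psi}
\tr_PD^2\psi>0\quad\text{for every hyperplane }P.
\end{equation}

Next we separate the sheets. Let $U=\{|y|<r_0,\ |z|<r_0\}$ with $r_0$ small, and let $X$ be the universal cover of $U\setminus\Gamma$. It is contractible, so the lift of $T$ equals $\del f$ for an integer-valued $f$, which is locally bounded by (A). A loop linking $\Gamma$ has intersection number $\pm1$ with $T$. So the generating deck transformation changes $f$ by $\pm1$.

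Lift the top and bottom sheets together with the short segments joining them. Let $\Sigma$ and $\Sigma'$ be the closures of the components of the lifted regular set which contain the two lifts. The values of $f$ on the two sides of a component are constant along it, and $f$ is strictly monotone across the $Q$ sheets. So the two components are different, and $\Sigma\cap\Sigma'=\emptyset$ by (B). For the same reason, the part of $\Sigma\cup\Sigma'$ over a compact subset of $U\setminus\Gamma$ is compact.

Fix $r_1<r_0$. For small $t>0$ put $\psi_t=\psi-t$. Minimize $\int ds/\psi_t$ among paths in $X$ from $\Sigma$ to $\Sigma'$ which lie over $\overline{B_{r_1}}\cap\{\psi_t>0\}$. Along a minimizing sequence the oscillation of $\log\psi_t$ is bounded, while the Euclidean length is bounded below. Hence $\psi_t$ is bounded below, and a minimizing path exists.

We claim this path meets $\del B_{r_1}$. Otherwise it is a geodesic of $\psi_t^{-2}|dx|^2$. Small geodesic balls touch $\Sigma$ and $\Sigma'$ at its endpoints. So these are smooth points by (A), and the path meets both hypersurfaces orthogonally. Its Euclidean unit tangent $\nu$ satisfies $\nu'=-(D\psi)^\perp/\psi_t$. Choose an orthonormal normal frame with $V_j'=(\psi_j/\psi_t)\nu$, where $\psi_j=D\psi\cdot V_j$. Vary the path in the direction $V_j$, keeping its endpoints on $\Sigma$ and $\Sigma'$. The boundary terms in the second variations sum to zero, because both hypersurfaces are minimal. What remains is
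\[
\sum_j\int\Big(D^2(\psi_t^{-1})(V_j,V_j)-\frac{2\psi_j^2}{\psi_t^3}\Big)ds=-\int\frac{\tr_{\nu^\perp}D^2\psi}{\psi_t^2}\,ds .
\]
This is negative by \eqref{eqn:psi}, which proves the claim.

So the minimizing path either crosses the annulus $\{r_1/2\le r\le r_1\}$, or joins $\Sigma$ to $\Sigma'$ over the compact set $\{r_1/2\le r\le r_1,\ \psi\ge0\}$. In both cases its length is at least some $c>0$ independent of $t$. Letting $t\to0$, we find that the segment joining the top and bottom sheets at scale $r$ has $\int ds/\psi\ge c$. This segment has length at most $2re(r)$, and on it $\psi\ge c\,rG(r)$. The lemma follows with $K_0=4K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Take $p=0$. By Lemma \ref{lem:cone} we may assume $Q\ge2$. If the top and bottom sheets are disjoint, Lemmas \ref{lem:decay} and \ref{lem:hopf} give $\log(1/r)\le C\exp((3K_0+1)I(r))$ for all small $r$. This contradicts the hypothesis, with $c(n)=1/(3K_0+1)$.

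So the sheets coincide. In a small ball they lie in a component $M$ of the interior regular set, of multiplicity $Q$. Since $Q\|[M]\|\le\|T\|$, every blow-up of $[M]$ at $0$ has multiplicity $1$ on the heavy side and $0$ on the light side. By (B), $\del[M]=[\Gamma]$. Hence $T-[M]$ is minimizing and has no boundary, and its tangent cones at $0$ are hyperplanes of multiplicity $Q-1$. By (A) it equals $(Q-1)[N]$ near $0$, with $N$ smooth. As $Q\ge2$ we have $M\subset N$ near $0$, so $0$ is regular.
\end{proof}

\vspace{3mm}

We now construct the curve of Theorem \ref{thm:main2}. It depends on a large absolute constant $\Lambda$, and on a number $\kappa_0$ which is small depending on $\Lambda$. From here on $C_0$ denotes absolute constants, while $c$ and $C$ may depend on $\Lambda$. We write $o(1)$ for quantities which tend to $0$ with $\kappa_0$, uniformly in the index $m$. Put $r_0=1$ and
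\begin{gather*}
\kappa_m=2^{-m}\kappa_0,\qquad g_m=\kappa_m^{400},\\
\lambda_m=e^{-\Lambda/\kappa_m}r_m,\qquad R_m=e^{-2\Lambda}\lambda_m,\qquad r_{m+1}=g_m^7R_m .
\end{gather*}
The function $k(t)=(\kappa_0^{-1}+\log(1/|t|))^{-1}$ is comparable to $\kappa_m$ for $r_{m+2}\le|t|\le r_m$.

For $|t|\le3$ the curve is
\[
t\mapsto\big(t,\ \varphi(t)+|t|k(t)^{404}e^{i\vartheta(t)}\big)\in\R\times\R^2,\qquad\vartheta'=|t|^{-1}k^{-403}.
\]
This is a helix of slope about $k$ and pitch about $|t|k^{403}$, wound around a \emph{core} $\varphi=(\varphi_2,\varphi_3)$ which vanishes for $|t|\ge1$. Cut off the helix in $3\le|t|\le4$. Close the curve by a smooth embedded arc of bounded length in $\{|x_3|\le g_0\}$, whose projection stays outside the disc of radius $4$ and turns counterclockwise through the angle $3\pi$. Near the origin the projected curve then has winding number $2$ on the side of increasing $x_2$, and $1$ on the other side.

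We define the core on $r_{m+1}\le|t|\le r_m$ by induction on $m$. At stage $m$ we use coordinates obtained by a rotation about the $x_1$-axis, which we call the $m$-th frame; the $0$-th frame is the standard one. Let $\chi_{a,b}$ be an even cutoff with values in $[0,1]$, supported in $a<|t|<b$, equal to $1$ on $2a\le|t|\le b/2$, and with scale-invariant derivative bounds. Fix $\zeta\in C_c^\infty((1/2,3/4))$ with $\int\zeta=1$. Dropping the index $m$, and writing $d=g^5R$, set
\begin{equation}\label{eqn:core}
\varphi_2=\kappa|t|\chi_{\lambda,r}(t),\qquad\varphi_3=sR\,\zeta(t/R)+\frac a2\,\frac{t^2d}{t^2+d^2}\,\chi_{g^6R,\,g^4R}(t).
\end{equation}
The term $\varphi_2$ bends the curve. The first term of $\varphi_3$ will measure the slope of the light sheet, and the second will correct it.

The numbers $s$ and $a$ are chosen as follows. For $|s'|\le g^2$, let $\Gamma_{s'}$ be the curve obtained by putting $s=s'$ and $a=0$ in \eqref{eqn:core}, and $\varphi=0$ for $|t|\le r_{m+1}$. Let $R^2\mathcal A(s')$ be the least mass of an integral current bounded by it. Then
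\begin{equation}\label{eqn:choice}
\begin{gathered}
s\text{ is a minimum point of }\mathcal A(s')+g^{-3}s'^2,\\
a\text{ is the point of }[-e^{2\Lambda}g,\,e^{2\Lambda}g]\text{ nearest to }-2g^{-3}s.
\end{gathered}
\end{equation}
Since $\mathcal A$ is $C_0$-Lipschitz, $|s|\le C_0g^3$. The $(m+1)$-th frame is obtained by the small rotation which makes the plane $\{x_3=ax_2/2\}$ horizontal.

This defines $\Gamma$. Writing it near $0$ as $z=z(t)$, we have $|z'|\le Ck$ and $|z''|\le C|t|^{-1}k^{-402}$. To estimate $|z'(t)-z'(t')|$ when $|t-t'|=\tau$ is small, use the first bound if $|t|\le2\sqrt\tau$ and the second otherwise. This gives the modulus of continuity $C/|\log\tau|$.

Let $T$ be any minimizer with boundary $[\Gamma]$. We will prove the following by induction.

\smallskip
$(\mathrm H_m)$ \emph{In the $m$-th frame, $\spt T\cap B_{2r_m}\subset\{|x_3|\le g_mr_m\}$. Over the disc of radius $r_m$, the projection of $T\llcorner B_{2r_m}$ has multiplicity $2$ on the side of increasing $x_2$, and $1$ on the other side.}
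\smallskip

The convex hull property gives $(\mathrm H_0)$. In the next three lemmas we assume $(\mathrm H_m)$, work in the $m$-th frame, rescale so that $r_m=1$, and drop the index $m$.

Write points as $(x,x_3)$ with $x\in\R^2$, and let $D_u(q)\subset\R^2$ denote a disc. An inequality holds \emph{over} a subset of $D_1$ if it holds at all points of $\spt T\cap B_2$ above that subset. Let $\gamma=\{x_2=\varphi_2(x_1)\}$. It divides $D_1$ into a heavy side and a light side. The later frames differ from ours by angles $O(g)$, so for $|t|\le1$
\[
|\varphi_2|\le\kappa|t|,\qquad|\varphi_2'|\le C\kappa,\qquad|\varphi_3^{(j)}|\le Cg|t|^{1-j}\quad(0\le j\le3).
\]
The helix lies within $Cg\kappa^4|t|$ of the core. We put
\[
h=\kappa^{-2}g,\qquad\delta=\kappa^3g .
\]

We record two tools. The first is a mass bound. Suppose $q\in\gamma$, $u\ge\max\{g|q|,g^{10}R\}$, and $|x_3|\le H=\kappa^2u$ over $D_{2u}(q)\subset D_1$. Let $M(v)$ be the mass of $T$ over $D_v(q)$. Comparing $T$ with its projection, plus vertical walls, gives
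\[
M(v)\le(3/2+o(1))\pi v^2+HM'(v)\quad\text{for a.e. }v\in(u,2u).
\]
The total mass of $T$ is at most $e^{C/\kappa}u^2$, while $e^{-u/H}=e^{-1/\kappa^2}$. Integrating the differential inequality therefore yields
\begin{equation}\label{eqn:mass}
M(u)\le(3/2+o(1))\pi u^2 .
\end{equation}
By (D), on such a disc $T$ is $o(1)$-close, after rescaling, to the horizontal flat cone with $Q=2$.

The second tool is the maximum principle. Let $\Psi$ be a strict supersolution of the minimal surface equation on a domain $\Omega$. If $x_3\le\Psi$ over $\del\Omega$, and at the points of $\Gamma$ above $\Omega$, then $x_3\le\Psi$ over $\Omega$. This applies to $\Psi=\psi-g^2|x|$ whenever $\psi$ is harmonic and $|D\psi|+|x||D^2\psi|\le g^{3/4}$. We only write out upper bounds, as the lower bounds are proved in the same way.

The next lemma shows that the helix binds all the sheets to itself.

\begin{lemma}\label{lem:pin}
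Let $p\in\gamma$ with $g^9R\le|p|\le1/2$, and suppose $|x_3|\le100h|p|$ over $D_{|p|/4}(p)$. Put $\sigma=\kappa^{-16}g|p|$. Then:
\begin{enumerate}
\item if $q\in\gamma\cap D_{|p|/8}(p)$, then $\spt T\cap B_2\setminus\Gamma$ contains no smooth graph over $D_\sigma(q)$;
\item $|x_3-\varphi_3(p_1)|\le\delta|p|$ over $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $|p|=1$. The pitch of the helix is now comparable to $\ell=\kappa^3g$.

(1) Suppose $N$ is such a graph. It contains the light sheet, so it has multiplicity one and is oriented upwards. By \eqref{eqn:mass}, $T_0=T-[N]$ has mass at most $(1/2+o(1))\pi\sigma^2$ over $D_\sigma(q)$. Lemma \ref{lem:density} gives $\theta_{T_0}(p',\ell)\le1/2+\eta$ for all $p'\in\Gamma$ above $D_{c\sigma}(q)$. By (F), in $B_{c\ell}(p')$ the current $T_0$ is a surface with boundary, with curvature at most $C/\ell$.

Deform $N$ over $D_{\sigma/2}(q)$ to a graph $N'$ which equals $\{x_3=\varphi_3(x_1)\}$ over $D_{\sigma/4}(q)$. This can be done with gradient $O(h/\sigma)$, so it costs area at most $Ch^2$.

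Above $D_{c\sigma}(q)$ the helix crosses $N'$ at $c\sigma/\ell$ or more points, spaced at least $c\ell$ apart. At each of them the derivative of $x_3-\varphi_3(x_1)$ along $\Gamma$ has size at least $c\kappa$. From such a point move a distance $\kappa^3\ell$ into $T_0$, and then at most $C\kappa^2\ell$ parallel to $\Gamma$. We reach a point, at distance at least $c\kappa^3\ell$ from $\Gamma$, where the tangent planes of $T_0$ and $N'$ cross at an angle at least $c\kappa$.

In the ball of radius $u=c\kappa^3\ell$ about this point, replace both surfaces by their tangent discs and thin connecting strips. This costs at most $Cu^3/\ell\le C\kappa^3u^2$. One half of each disc can be joined to form an oriented disc, folded by an angle at least $c\kappa$. Pushing in the fold saves area $c\kappa^2u^2$. The total saving is at least
\[
c\kappa^2u^2\sigma/\ell\ge c\kappa^{-5}g^2 .
\]
This exceeds $Ch^2=C\kappa^{-4}g^2$, and contradicts minimality.

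(2) Translate vertically so that $\varphi_3(p_1)=0$. Above $D_{4\kappa^4}(p)$, the curve $\Gamma$ has $|x_3|\le Cg\kappa^4=o(\delta)$. The Caccioppoli inequality for $(x_3-\delta/8)_+$ and \eqref{eqn:mass} show that the integral of $|\nabla x_3|^2$ over the part of $T\llcorner\{x_3>\delta/8\}$ above $D_{2\kappa^4}(p)$ is at most $Ch^2$.

Cover $\gamma\cap D_{\kappa^4}(p)$ by discs $D_\sigma(q_i)$, whose centers lie on $\gamma$, are $\sigma/2$-separated, and include $p$. Call $q_i$ \emph{bad} if some point over $D_\sigma(q_i)$ has $x_3\ge\delta/2$.

For a bad $q_i$, the part of the above integral over $D_{4\sigma}(q_i)$ is at least $c\delta^4/\sigma^2$. Indeed, suppose not. Use the curvature bound in (A), and the interior gradient estimate for the harmonic function $x_3$, on balls of radius $c\delta$. They give $|\nabla x_3|\le\delta/(100\sigma)$ at all points over $D_{3\sigma}(q_i)$ with $x_3\ge\delta/4$. The surface through the high point then continues as a graph over $D_\sigma(q_i)$ of height greater than $\delta/4$, contrary to (1). So the number of bad points is at most $Ch^2\sigma^2/\delta^4=C\kappa^{-48}$. We count $p$ as bad too.

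Let $\Omega$ be the part of $D_{\kappa^4}(p)$ on one side of $\gamma$, with the closed bad discs removed. Let $\theta_q$ be the polar angle about $q$, measured from the direction $\pm e_2$ which points into this side. Then $|\theta_q|\le\pi/2+o(1)$ on $\Omega$ for $q\in\gamma$. Put
\[
\Psi=\frac\delta2+Ch\Big(\frac{|x-p|}{\kappa^4}\Big)^{1/2}\cos\frac{2\theta_p}3+Ch\sum_{q_i\text{ bad}}\Big(\frac\sigma{|x-q_i|}\Big)^{1/2}\cos\frac{2\theta_{q_i}}3 .
\]
Each nonconstant term $f$ satisfies $-\Delta f\ge c|D^2f|>0$, and $|D\Psi|\le Ch/\sigma=o(1)$. So $\Psi$ is a strict supersolution, and $x_3\le\Psi$ over $\Omega$.

Choose a circle about $p$, with radius in $[\sqrt g,2\sqrt g]$, at distance at least $c\kappa^{48}\sqrt g$ from all bad points. On it $\Psi\le\delta/2+Ch\kappa^{-80}g^{1/4}\le\delta$, on both sides of $\gamma$. By the convex hull property $x_3\le\delta$ over the enclosed disc.
\end{proof}

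With the sheets bound to the core, we can estimate the two sides of $\gamma$ separately. Below, $(r,\theta)$ are polar coordinates about $0$, with $\theta$ measured from the direction $\pm e_2$ pointing into the side under consideration.

\begin{lemma}\label{lem:sector}
The following hold.
\begin{enumerate}
\item For $g^8R\le u\le1$ we have $|x_3|\le hu$ over $D_u$. Consequently, Lemma \ref{lem:pin} applies at every $p\in\gamma$ with $g^8R\le|p|\le1/2$.
\item Let $g^7R\le u$ and $3u<v\le1/2$, and let $\Omega$ be the part of $\{gu<r<v\}$ on one side of $\gamma$. Suppose that $\Omega\cap\{r>3u\}\subset\{|\theta|\le\alpha\}$, where $|\alpha-\pi/2|\le\kappa$, and put $\mu=\pi/(2\alpha)$. Let $w$ be harmonic near $\overline\Omega$, with $|w|/r+|Dw|+r|D^2w|\le Cg$, and with $|w-\varphi_3|\le Cg^2r$ on $\gamma\cap\overline\Omega$. Suppose $|x_3-w|\le Agv$ over $\overline\Omega\cap\{r=v\}$, where $A>0$ depends only on $\Lambda$. Then
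\[
|x_3-w|\le C_0Agv\,\big(\max\{r,u\}/v\big)^\mu\quad\text{over }\overline\Omega.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $r^{-\kappa}\le C$ and $r^{-\kappa^2}\le2$ for $r\ge g^9R$.

(1) Suppose not, and let $u_*\le\kappa^2$ be the supremum of the radii at which the bound fails. The maximum of $|x_3|$ over $\overline{D_{u_*}}$ is then $hu_*$. Lemma \ref{lem:pin} applies for $u_*/100\le|p|\le1/2$, and gives $|x_3|\le Cgr$ over this part of $\gamma$. On either side of $\gamma$ in $\{u_*/100<r<1/2\}$, take $\nu=1-2\kappa$ and
\[
\Psi=\kappa^{-3/2}g\,r^\nu\cos\nu\theta+3hu_*\Big(\frac{u_*}{100\,r}\Big)^{1/2}\cos\frac\theta2-g^2r .
\]
Here $|\theta|\le\pi/2+\kappa$, so $\cos\nu\theta\ge\kappa$. The first term thus dominates the height over $\gamma$, on $\Gamma$, and over the outer arc. The second dominates it over the inner arc. Hence $|x_3|\le\Psi\le hu_*/2$ over $\{r=u_*\}$. This contradicts the convex hull property.

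(2) Rescale so that $v=1$. Take $\nu=\mu-\kappa^2$ and
\[
\Psi=w+Ag\big(15r^\nu\cos\nu\theta-4r^2\cos2\theta+u^\nu\big)-g^2r .
\]
On the outer arc the bracket is at least $2$. Over $\gamma$ and on $\Gamma$ we have $|x_3-w|\le2\delta r$, by (1). At these points the bracket is at least $c\kappa^2r$ if $r>3u$, and at least $u^\nu/2$ otherwise. On the inner arc the bracket is at least $u^\nu/2$, while $|x_3-w|\le2hgu$. So $x_3\le\Psi$ over $\Omega$, which gives the estimate.
\end{proof}

\begin{lemma}\label{lem:stage}
If $\Lambda$ is large, and $\kappa_0$ is small depending on $\Lambda$, then $(\mathrm H_m)$ implies $(\mathrm H_{m+1})$.
\end{lemma}

\begin{proof}
Put $g'=e^{-\Lambda/2}g$. In each application of Lemma \ref{lem:sector}(2), the omitted disc $D_{gu}$ is covered by Lemma \ref{lem:sector}(1).

We first pass through the bend. Apply Lemma \ref{lem:sector}(2) with $w=0$, $u=\lambda$ and $v=1/2$. On the heavy side take $\alpha=\pi/2-\arctan\kappa$, so that $\mu\ge1+\kappa/2$. On the light side take $\alpha=\pi/2+\kappa$, so that $\mu\ge1-\kappa$. Over $D_\lambda$ we get
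\[
|x_3|\le C_0g'\lambda\ \text{ on the heavy side},\qquad|x_3|\le Kg\lambda\ \text{ on the light side},
\]
where $K=C_0e^\Lambda$. For $g^7R\le r\le\lambda$ the curve $\gamma$ is the $x_1$-axis. A further application, with $u=R$, $v=\lambda$ and $\alpha=\pi/2$, gives $|x_3|\le C_0g'R$ over the heavy side of $D_R$.

Next we show that the light sheet is almost planar over $D_R$. Use units in which $\lambda=1$. For $|t|\le1/2$, use the barrier
\[
2\delta+Kg\big(15|x_2|+4(x_1-t)^2-5x_2^2\big)
\]
on the light side of $D_{1/2}((t,0))\setminus \overline{D_g}$. It gives $|x_3|\le2\delta+15Kg|x_2|$ over the light side of $D_{1/2}$. So along any sequence with $\kappa\to0$, the height over this side, divided by $g$, subconverges uniformly to a harmonic function which is bounded by $K$ and vanishes on the axis. By odd reflection, this function is within $C_0K|x|^2$ of a multiple of $x_2$. Since $R=e^{-2\Lambda}\lambda$, for small $\kappa_0$ there is $b$ with $|b|\le C_0Kg\le e^{2\Lambda}g$ and
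\begin{equation}\label{eqn:kink}
|x_3-b\min\{x_2,0\}|\le C_0g'R\quad\text{over }\overline{D_R} .
\end{equation}

We now show that $a$ is close to $b$. Use units in which $R=1$. Multiply $\zeta(x_1)$ by fixed cutoffs in $x_2$ and $x_3$, equal to $1$ near $0$, to get a function in $C_c^\infty(B_1)$, still denoted by $\zeta$. Let
\[
\mathcal F=\int\nabla x_3\cdot\nabla\zeta\,d\|T\|
\]
be the first variation of $T$ along $\zeta e_3$. On $\Gamma\cap\spt\zeta$ we have $x_3=o(g)$. So (C) with $X=x_3D\zeta$, together with \eqref{eqn:kink} and the closeness of $T$ to the flat cone, gives
\[
\mathcal F=-\int x_3\,\tr_TD^2\zeta\,d\|T\|+o(g),\qquad\Big|\mathcal F+b\int_{\{x_2<0\}}x_2\,\Delta\zeta\,dx\Big|\le C_0g'.
\]
By Green's formula the last integral equals $-1$. Thus $|\mathcal F-b|\le C_0g'$.

The curves $\Gamma$ and $\Gamma_s$ differ only by arcs of length $O(g^4)$ near $0$, so they cobound a current of mass at most $Cg^8$. The map $\mathrm{id}+\tau\zeta e_3$ takes $\Gamma_s$ to $\Gamma_{s+\tau}$. By \eqref{eqn:choice} and the minimality of $T$,
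\[
-g^{-3}(2s\tau+\tau^2)\le\mathcal A(s+\tau)-\mathcal A(s)\le\tau\mathcal F+C\tau^2+Cg^8 .
\]
Taking $\tau=\pm g^5$ gives $|\mathcal F+2g^{-3}s|\le Cg^2$. Hence $|a-b|\le C_0g'$. Note that this holds for every minimizer $T$, whatever choices are made at later stages.

Finally we pass through the correction. Let $\xi=x_1-ix_2$ on the heavy side and $\xi=x_1+ix_2$ on the light side, and put
\[
w=\frac a2\Big(x_2+\mathrm{Im}\,\frac{\xi^2}{\xi-id}\Big).
\]
This is harmonic on each side, and equals $\frac a2t^2d/(t^2+d^2)$ at $(t,0)$. It satisfies
\[
w=a\min\{x_2,0\}+O(gd),\qquad w=ax_2/2+O(gr^2/d).
\]
Also $|w-\varphi_3|\le Cg^2r$ on $\gamma$ for $g^8R\le r\le R$. For $r\ge g^7R$ this follows from \eqref{eqn:core}. For smaller $r$ it holds because the core there is within $Cg^3r$ of the plane $\{x_3=ax_2/2\}$.

Apply Lemma \ref{lem:sector}(2) on both sides, with this $w$ and with $u=g^7R$, $v=R$, $\alpha=\pi/2$. By \eqref{eqn:kink} we may take $A=C_0e^{-\Lambda/2}$. We conclude that
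\[
|x_3-ax_2/2|\le C_0e^{-\Lambda/2}g\,r_{m+1}\quad\text{over }D_{2r_{m+1}}.
\]
Choose $\Lambda$ so that $C_0e^{-\Lambda/2}\le2^{-400}$. This gives the height bound in $(\mathrm H_{m+1})$. The multiplicities are intersection numbers of $T$ with vertical segments, and are unchanged by the small rotation of the frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We have checked the regularity of $\Gamma$, and $(\mathrm H_m)$ holds for all $m$.

By (E), every point of $\Gamma\setminus\{0\}$ is regular. None is of type (2). Otherwise, by (B), the components of $\spt T\setminus\Gamma$ containing $N^+$ and $N^-$ would have boundaries $[\Gamma]$ and $-[\Gamma]$. Their sum would be a nonzero compact minimizing cycle, which is impossible. Likewise every component has nonzero boundary. So $M=\spt T\setminus\Gamma$ is connected and has multiplicity one, and $\spt T\setminus\{0\}$ is a surface with boundary.

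Fix $m$ and normalize as above. Take $p\in\gamma$ with $|p|=1/4$, and let $u=|p|/100$. Choose $q_1,q_2,q_3\in\gamma\cap D_{4u}(p)$ at mutual distances at least $3u$. Over $D_{10u}(p)\cap\{|x_2|>u/10\}$, the surface $M$ consists of three disjoint sheets, two heavy and one light.

Over $D_u(q_i)$, exactly one component $M_i$ of $M\cap B_2$ is adjacent to $\Gamma$. Any other component with a point over $D_{u/2}(q_i)$ would, by (A), contain a graph over $D_{u/2}(q_i)$. This is excluded by Lemma \ref{lem:pin}(1). So $M_i$ meets all three sheets.

Consider the three disjoint connected sets $M_i$, and the parts of the three sheets over $\{|x_2|>2u\}$. Each $M_i$ is joined to each of these parts by an arc which runs in that sheet in the $x_2$-direction. The nine arcs are disjoint. Hence the part of $M$ over $D_{10u}(p)$ contains an embedded complete bipartite graph $K_{3,3}$, and so it has positive genus. For different $m$ these parts of $M$ are disjoint, and they converge to $0$. Therefore $M$ has infinite genus in every neighborhood of $0$.
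\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.

\bibitem{Bo} T. Bourni, \emph{Allard-type boundary regularity for $C^{1,\alpha}$ boundaries}, Adv. Calc. Var. 9 (2016).

\bibitem{DDH} C. De Lellis, G. De Philippis and J. Hirsch, \emph{Nonclassical minimizing surfaces with smooth boundary}, J. Differential Geom. 122 (2022).

\bibitem{DDHM} C. De Lellis, G. De Philippis, J. Hirsch and A. Massaccesi, \emph{On the boundary behavior of mass-minimizing integral currents}, Mem. Amer. Math. Soc. 291 (2023).

\bibitem{DMYZ} W. Du, C. Mooney, Y. Yang and J. Zhu, \emph{A half-space Bernstein theorem for anisotropic minimal graphs}, arXiv:2312.07519.

\bibitem{EW} N. Edelen and Z. Wang, \emph{A Bernstein-type theorem for minimal graphs over convex domains}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022).

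\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Fl} W. H. Fleming, \emph{An example in the problem of least area}, Proc. Amer. Math. Soc. 7 (1956), 1063--1074.

\bibitem{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966), 68--73.

\bibitem{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.

\bibitem{Il} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

\bibitem{KM} V. Kozlov and V. Maz'ya, \emph{Asymptotic formula for solutions to elliptic equations near the Lipschitz boundary}, Ann. Mat. Pura Appl. 184 (2005).

\bibitem{NR} M. Novack and R. Resende, \emph{Existence of flat blowups at boundary points of anisotropic minimizing hypercurrents}, arXiv:2609.18838.

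\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{St} S. Steinbr\"uchel, \emph{Boundary regularity of minimal oriented hypersurfaces on a manifold}, arXiv:2005.05180.

\bibitem{Wh83} B. White, \emph{Regularity of area-minimizing hypersurfaces at boundaries with multiplicity}, in Seminar on minimal submanifolds, Ann. of Math. Stud. 103, 1983.

\bibitem{Wh96} B. White, \emph{Half of Enneper's surface minimizes area}, in Geometric analysis and the calculus of variations, International Press, 1996.

\end{thebibliography}

\end{document}
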